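\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\OEps}{\mathcal O_{\mathcal E}}
\newcommand{\BB}{\mathscr B}
\newcommand{\MM}{\mathscr M}
\newcommand{\gM}{\mathfrak M}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\be}{\mathbf e}
\newcommand{\bb}{\mathbf b}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}

\title[Reductions of crystalline representations]{On the reductions of crystalline representations of arbitrary dimension}
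\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a crystalline representation of the Galois group of a $p$-adic field, of any dimension, with Hodge--Tate weights in $[0,h]$. We attach ``balanced slopes'' to its filtered $\varphi$-module and show that they give the tame inertia weights of the reduction of $V$ up to an error of order $\log_p h$. When the reduction is generic to that depth we compute it exactly, by Hermite--Pad\'e approximation. For small slopes we deduce an analogue in all dimensions of the conjecture of Breuil, Buzzard, and Emerton. The weights may be exponentially large in $p$.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Background}
Let $p$ be an odd prime, let $K$ be a finite extension of $\QQ_p$, and let $V$ be a crystalline representation of $G_K$ of dimension $n\geqslant2$, with Hodge--Tate weights in $[0,h]$ for an integer $h\geqslant1$. We write $\ov V$ for the semisimplified reduction of a stable lattice in $V$. Since $V$ is determined by its filtered $\varphi$-module, so is $\ov V$, and the problem is to say how.

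Most of the work on this problem concerns the two-dimensional representations $V_{k,a_p}$ of $G_{\QQ_p}$. It has been guided by the following conjecture of Breuil, Buzzard, and Emerton (see \cite{BG16}).

\begin{conjecture}\label{conj}
If $k$ is even and $\ov V_{k,a_p}$ is reducible, then $v_p(a_p)\in\ZZ$.
\end{conjecture}

For large slopes $\ov V_{k,a_p}$ was computed by Berger, Li, and Zhu \cite{BLZ04} and by Bergdall and Levin \cite{BL22}. Arsovski \cite{Ars1,Ars2} computed it for slopes less than $\frac{p-1}2$ on the ``non-subtle'' components of weight space, and Bhattacharya, Ghate, and Vangala \cite{BGV26} treated most fractional slopes less than $p-1$. Liu, Truong, Xiao, and Zhao \cite{LTXZ} proved conjecture~\ref{conj} for $p\geqslant11$ and very generic reductions. Apart from the large slope theorems, these results use the representation theory of $\GL_2(\QQ_p)$.

Much less is known in other cases. For $n=2$ and $K$ unramified there are analogues of the large slope theorems \cite{Dou10,Guz24a}, and results for some weights below $2p$ \cite{Guz24b}. For general $n$ and $K$ unramified, Fontaine--Laffaille theory \cite{FL82} solves the problem when $h\leqslant p-2$. For larger $h$, Bhatt, Gee, and Kisin \cite{BGK26} restrict the possible $\ov V$ in terms of the Hodge--Tate weights alone.

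In this article we relate $\ov V$ to the filtered $\varphi$-module for all $n$, for ramified as well as unramified $K$, and for all slopes. The results are informative for $h\leqslant p^{cp}$, where $c>0$ depends only on $n$ and $[K:\QQ_p]$, and $p$ is large in terms of these.

\subsection{Results}
Let $e$ and $f$ be the ramification index and the residue degree of $K$. We assume throughout that $p>e$. Fix a uniformizer $\pi$ of $K$, normalize the valuation $v$ by $v(p)=e$, and put
\[\Delta=1+\log_ph.\]
The letter $C$ denotes a sufficiently large constant that depends only on $n$ and $[K:\QQ_p]$.

Let $E$ be the coefficient field of $V$, a finite extension of $\QQ_p$ with ring of integers $\OO$, uniformizer $\varpi$, and residue field $\FF$. We take it large enough to contain the conjugates of $K$ and the crystalline Frobenius eigenvalues, and for $V$ to have a lattice whose reduction is a direct sum of absolutely irreducible representations, each induced from a character of an unramified extension.

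We have $D=D_{\mathrm{cris}}(V^\vee)=\bigoplus_{i\in\ZZ/f}D_i$, according to the embeddings $\iota_i$ into $E$ of the maximal unramified subfield of $K$. We number them so that $\varphi$ maps $D_{i-1}$ to $D_i$. If $\tau:K\to E$ extends $\iota_i$ we write $\tau\mid i$. Such a $\tau$ gives a filtration $\Fil_\tau$ of $D_i$, with jumps $0\leqslant h_{\tau,1}\leqslant\cdots\leqslant h_{\tau,n}\leqslant h$.

For $\theta\in\ZZ_{(p)}/\ZZ$ let $\psi_\theta$ be the reduction of the character $g\mapsto g(\pi^\theta)/\pi^\theta$ of the inertia group $I_K$. For each $i$, after extending $\iota_i$ to algebraic closures of the residue fields, we can write
\[\ov V|_{I_K}\cong\textstyle\bigoplus_{j=1}^n\iota_i\circ\psi_{\theta_{i,j}}.\]
We call the $\theta_{i,j}$ the \emph{exponents} of $\ov V$. Over $\QQ_p$, for instance, $\omega^m$ has exponent $\frac m{p-1}$ and $\omega_2^m$ has exponent $\frac m{p^2-1}$. Let $\|\cdot\|$ be the distance to the nearest integer. A family $(a_{i,j})$ is \emph{$\gamma$-separated} if $\|a_{i,j}-a_{i,l}\|\geqslant\gamma$ for all $i$ and all $j\ne l$.

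We write norms additively, so that $x(cw)=v(c)+x(w)$ and $x(w+w')\geqslant\min\{x(w),x(w')\}$, and we use the same letter for the induced norms on exterior powers. Let $\BB$ be the set of families $x=(x_i)$ of real-valued norms on the $D_i$. Any two norms have a common orthogonal basis $(\be_{i,j})$. The formula
\[\rho(x,y)^2=\textstyle\sum_{i,j}(x_i(\be_{i,j})-y_i(\be_{i,j}))^2\]
makes $\BB$ a Euclidean building. For $x\in\BB$ put $x^+=x\circ\varphi$ and $x^-=x\circ\varphi^{-1}$. Fix a generator $\delta_{\tau,m}$ of the top exterior power of each non-zero $\Fil^m_\tau$, and define
\[\mathscr F_x(z)=p\,\rho(z,x^-)^2+\rho(z,x^+)^2-2(p-1)\textstyle\sum_{\tau}\sum_{m\geqslant1}z(\delta_{\tau,m}).\]
We say that $x$ is \emph{balanced} if $\mathscr F_x$ attains its minimum at $x$. In that case the numbers
\[d_{i,j}=x_i^+(\be_{i,j})-x_i(\be_{i,j}),\qquad d_{i,1}\leqslant\cdots\leqslant d_{i,n},\]
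computed in a common orthogonal basis of $x$ and $x^+$, are the \emph{balanced slopes}. They are the valuations of the elementary divisors of $\varphi$ with respect to $x$.

\begin{theorem}\label{thmA}
\begin{enumerate}
\item Balanced norms exist, and they all have the same balanced slopes.
\item The exponents of $\ov V$ can be ordered so that, for all $i$ and $j$,
\[\Big\|\theta_{i,j}-\frac{d_{i,j}}{p-1}\Big\|\leqslant\frac{C\Delta}{p}.\]
\end{enumerate}
\end{theorem}

There is no hypothesis here on the slopes, on the filtration, or on $\ov V$. For $V_{k,a_p}$ the smaller balanced slope is $\min\{v(a_p),\frac{k-1}{p+1}\}$ (see the end of section~\ref{secC}), which exhibits the threshold $\frac{k-1}{p+1}$ discussed in \cite{BG16}. The logarithm cannot be removed. By theorem~1 in \cite{Ars2}, there are weights $k$ of size about $p^{j+1}$ for which the left side has size about $j/p$.

The second result computes $\ov V$ exactly. For $t\in\RR$ let $v_t$ be the Gauss valuation $v_t(\sum c_mu^m)=\inf_m(v(c_m)+mt)$. We assign to a matrix $Z$ of functions of $u$ a \emph{type} $(a,b)\in\RR^n\times\RR^n$. A term $cu^m$ in the entry $Z_{jl}$ then has \emph{degree} $m+a_j-b_l$, and we put
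\[v_t(Z)=\min\nolimits_{j,l}\big(v_t(Z_{jl})+(a_j-b_l)t\big).\]
The inverse of $Z$ has type $(b,a)$. A matrix is \emph{monomial} if each row and each column has exactly one non-zero entry, and that entry has the form $cu^m$.

Choose bases $\be_i$ of the $D_i$, and define $\Phi_i$ by $\varphi(\be_{i-1})=\be_i\Phi_i$. A \emph{Pad\'e system} in these bases consists of vectors $a_i\in\QQ^n$ and matrices $Q_i\in M_n(E[u,u^{-1}])$ of type $(a_i,a_i)$ with the following properties. Here $A_i=Q_i\Phi_i$ is given the type $(a_i,pa_{i-1})$.
\begin{itemize}
\item[(P1)] If $\tau\mid i$ and the column vector $w$ lies in $\Fil^m_\tau$, then $Q_iw$ vanishes to order at least $m$ at $u=\tau(\pi)$. Moreover $\det Q_i=\prod_{\tau\mid i}\prod_j(1-u/\tau(\pi))^{h_{\tau,j}}$.
\item[(P2)] All terms of $Q_i-1$ have degree $>0$.
\item[(P3)] All terms of $A_i$ have degree $\leqslant0$.
\item[(P4)] $A_i$ has coefficients in $\OO$, and its reduction $\ov A_i$ is monomial of degree $0$.
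\end{itemize}
The \emph{size} of the system is the least $B\geqslant1$ such that $v_1(Q_i)$ and $v_1(A_i^{\pm1})$ are at least $-B$ for all $i$. The matrices $\ov A_i$ define an explicit sum $V(\ov A)$ of induced representations with exponents $a_{i,j}$, which we recall in section~\ref{secKisin}.

\begin{theorem}\label{thmB}
\begin{enumerate}
\item Suppose that there is a Pad\'e system of size $B$ for which $(a_{i,j})$ is $\frac{6B}{p-2}$-separated. Then $\ov V\cong V(\ov A)$.
\item Suppose that the exponents of $\ov V$ are $\frac{C\Delta}p$-separated. Then a system as in \textup{(1)} exists, with $|(p-1)a_{i,j}-d_{i,j}|\leqslant C\Delta$. More precisely, there is a balanced norm $x$ such that any common orthogonal basis of $x$ and $x^+$ carries such a system, once its vectors are suitably ordered and scaled.
\end{enumerate}
\end{theorem}

For given bases and $a$, the vanishing conditions in (P1)--(P3) are finitely many linear equations. By (P4), the bound in (2) leaves at most a constant times $\Delta^{nf}$ candidates for $a$.

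Let $s_1\leqslant\cdots\leqslant s_n$ be the valuations of the eigenvalues of $\varphi^f$ on $D_i$. We say that $V$ has \emph{small slopes} if, for $0<k<n$,
\[\sum_{j\leqslant k}\Big(s_j-\sum_\tau h_{\tau,j}\Big)<\frac1{p+1}\,\min_i\sum_{\tau\mid i}(h_{\tau,k+1}-h_{\tau,k}).\]
For a two-dimensional representation of $G_{\QQ_p}$ with weights $(0,h)$ this says that $v(a_p)<\frac h{p+1}$. In this range the building disappears from the statements.

\begin{theorem}\label{thmC}
Suppose that $V$ has small slopes.
\begin{enumerate}
\item The $s_j$ are distinct and $\sum_id_{i,j}=s_j$. The eigenlines of $\varphi^f$ are orthogonal for every balanced norm.
\item Choose eigenvectors with $\varphi(\be_{i,j})=\alpha_{i,j}\be_{i+1,j}$. Let $F\subset E$ be a subfield that contains the conjugates of $K$ and over which the filtrations $\Fil_\tau$ are defined in these bases. Suppose that the exponents of $\ov V$ are $\frac{C\Delta}p$-separated. Then for each $i$ there is a partition of $\{1,\ldots,n\}$ into sets $J_i(W)$, indexed by the irreducible summands $W$ of $\ov V$, such that
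\[|J_i(W)|=\dim W\qquad\text{and}\qquad\sum_i\sum_{j\in J_i(W)}v(\alpha_{i,j})\in v(F^\times).\]
\end{enumerate}
\end{theorem}

Suppose that $K=\QQ_p$. Then part (1) and theorem~\ref{thmA} say that the tame inertia weights $(p-1)\theta_j$ are congruent to the slopes modulo $p-1$, up to an error of at most $C\Delta$. Part (2) says that, if the filtration is defined over an unramified field, the slopes split into groups with integral sums, one for each summand of $\ov V$. Thus a generic reduction is irreducible unless some proper non-empty set of slopes has an integral sum. For $n=2$ one can always take $F=\QQ_p$, and the conclusion is that of conjecture~\ref{conj}. That case is known for even weights by \cite{LTXZ}, and we do not remove the genericity hypothesis from it.

As a check, take $V=V_{k,a_p}$ of integral slope $s<\frac h{p+1}$, where $h=k-1$ and $p-1\nmid h-2s$. Take $\pi=-p$, eigenvectors with $\Fil^h=E(\be_1+\be_2)$, and $a=\frac1{p-1}(s,h-s)$. Put $r=\lceil\frac{h-2s}{p-1}\rceil$. The two entries in the first row of $Q$ are supported on the two parts of $S=\{0,\ldots,s\}\cup\{r,\ldots,r+h-s-1\}$. By (P1) their sum is proportional to
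\[\sum_{m\in S}\frac{(-u/p)^m}{\prod_{m'\in S\setminus\{m\}}(m-m')}.\]
The coefficient of $u^s$ in the upper left entry of $A$ is therefore
\[\alpha_1\,p^{-s}\,\tbinom{r+h-s-1}{s}\big/\tbinom{r-1}{s}.\]
On the region $\mathscr R_0$ of \cite{Ars2} this reduces to the constant $\lambda_{k,\nu}$ of theorem~2 there.

\subsection{The method}
We extend the integral structure of the Kisin module from the boundary of the disc inwards, by solving a Dirichlet problem. A theorem of Dwork and Robba shows that, on the circle $v(u)=1$, the solution is within a multiple of $\Delta$ of a norm on $D$. A contraction argument then makes Frobenius nearly an isometry, and a maximum principle shows that the resulting norm on $D$ is close to a balanced one.

Several ingredients have precedents. Balanced norms replace the strongly divisible lattices of \cite{FL82}, which Cornut \cite{Cor15} studied using buildings. The balancing condition is a semistability condition of the kind used in \cite{KLM09}. Yamashita and Yasuda \cite{Yas12} used hypergeometric polynomials and Pad\'e approximation to construct Wach modules of rank two over $\QQ_p$. The proof of lemma~\ref{dirichlet} uses bundles on a nodal surface as in \cite{BK11}, and Kisin modules are modified by a similar purity argument in \cite{BGK26}. The successive approximation in section~\ref{secB} is modelled on \cite{Ked05,BL22}.

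\section{Computing \texorpdfstring{$\ov V$}{V} by computing \texorpdfstring{$\ov M$}{M}}\label{secKisin}

From now on the constants implied by $O(\cdot)$ depend only on $n$ and $[K:\QQ_p]$, and not on $C$. By ``the circle $t$'' we mean the locus $v(u)=t$, and by ``the annulus $I$'' the locus $v(u)\in I$. Frobenius acts on functions by $u\mapsto u^p$. We put $P_i=\prod_{\tau\mid i}(u-\tau(\pi))$.

Let $\pi^\flat$ be a compatible system of $p$-power roots of $\pi$, and let $G_\infty\subset G_K$ be its stabilizer. Let $\OEps$ be the $\varpi$-adic completion of $\OO[[u]][1/u]$. We use Fontaine's anti-equivalence between representations of $G_\infty$ and \'etale $\varphi$-modules over $\OEps$, the latter being families indexed by $i\in\ZZ/f$. The groups $G_K$ and $G_\infty$ have the same tame quotient, so they have the same semisimple representations over $\FF$.

Suppose that a $\varphi$-module over $\FF((u))$ has monomial Frobenius matrices $\ov A_i$. There are unique vectors $a_i$ for which each $\ov A_i$ has degree $0$ in type $(a_i,pa_{i-1})$. The non-zero entries define a permutation $(i-1,l)\mapsto(i,j)$ of $\ZZ/f\times\{1,\ldots,n\}$. A cycle of length $rf$ is a $\varphi$-module of rank one for the unramified extension of $K$ of degree $r$. It therefore gives an induced representation, whose exponents are the $a_{i,j}$ on the cycle, and this representation is irreducible if the exponents at a given $i$ are distinct modulo $\ZZ$. We write $V(\ov A)$ for the sum over all cycles. By our choice of $E$, the $\varphi$-module of $\ov V$ has such a monomial basis.

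We use the following three known results without proof. In the first, parts (1) and (2) are due to Kisin \cite[\S1.2, \S1.3, \S2.1]{Kis06}. For part (3) see also \cite[\S4.4]{BMS18}, whose convention differs from ours by a Frobenius twist.

\begin{lemma}\label{kisin}
Let $T\subset V$ be a $G_K$-stable lattice. There are free $\OO[[u]]$-modules $\gM_i$ of rank $n$, and semilinear maps $\varphi:\gM_{i-1}\to\gM_i$ whose linearizations have cokernel killed by $P_i^h$, with the following properties.
\begin{enumerate}
\item $\gM\otimes\OEps$ is the $\varphi$-module of $T|_{G_\infty}$. We write $\ov M$ for its reduction modulo $\varpi$.
\item The vector bundle $\MM_i$ that $\gM_i$ defines on the open unit disc contains the constant bundle $D_i$, compatibly with $\varphi$. On the disc $v(u)>1/p$ the two differ only at the points $\tau(\pi)$ with $\tau\mid i$, where $\MM_i$ is generated by $\sum_m(u-\tau(\pi))^{-m}\Fil_\tau^m$. Away from the circle $1$ we have $\MM_i=\varphi^*\MM_{i-1}$.
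\item Let $u$ map to $[\pi^\flat]\in\Ainf$. Then $\gM\otimes\Ainf$ has a semilinear action of $G_K$, and after extension of scalars this action fixes $D$ pointwise.
\end{enumerate}
\end{lemma}

\begin{lemma}[{\cite[theorem 6.3.3]{Ked05}}]\label{kedlaya}
Base change from the bounded Robba ring to the Robba ring is fully faithful on \'etale $\varphi$-modules.
\end{lemma}

\begin{lemma}[{\cite{DR80}, \cite[theorem 18.2.1]{Ked10}}]\label{dwork}
Let $U=\sum_{r\geqslant0} U_rz^r$ be an invertible $n\times n$ matrix of analytic functions on the open unit disc over a complete extension of $\QQ_p$, with $U_0=1$. Suppose that the coefficients of $U^{-1}\,dU/dz$ have valuation at least $-c$, where $c\geqslant0$. Then $v(U_r)\geqslant-(n-1)(c+e\lceil\log_pr\rceil)$ for $r\geqslant1$.
\end{lemma}

\section{Norms}

We refer to \cite{GI63} for the basic facts on norms. In particular, over a local field a norm has an orthogonal basis adapted to any given flag. For two norms on the same space put $\dist(x,y)=\sup_{w\neq0}|x(w)-y(w)|$. If $\be$ is orthogonal for $x$ and $\bb=\be Y$ is orthogonal for $y$, then
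\begin{equation}\label{distance}
\sup(y-x)=-\min\nolimits_{j,l}\big(v(Y_{jl})+x(\be_j)-y(\bb_l)\big).
\end{equation}
The function $t\mapsto v_t(g)$ is concave for $g$ analytic on an annulus. So if $Y^{\pm1}$ are analytic on an annulus, and the norms of the basis vectors are affine in $t$, then the distance is convex in $t$. We use this repeatedly.

\begin{lemma}\label{matching}
In \eqref{distance}, suppose that $\dist(x,y)\leqslant\delta$. After reordering $\bb$ we have $|v(Y_{jj})+x(\be_j)-y(\bb_j)|\leqslant2n\delta$ for all $j$.
\end{lemma}

\begin{proof}
All the numbers $v(Y_{jl})+x(\be_j)-y(\bb_l)$ are at least $-\delta$. The same bound for $Y^{-1}$ gives $v(\det Y)+\sum x(\be_j)-\sum y(\bb_l)\leqslant n\delta$. So the sum of these numbers along some permutation is at most $n\delta$.
\end{proof}

\begin{lemma}\label{birkhoff}
Let $Z$ be a matrix of type $(a,a)$, analytic on the circle $t$, with $v_t(Z)>0$. Then $1+Z=(1+Z^+)(1+Z^-)$, where the terms of $Z^+$ have degree $>0$ and those of $Z^-$ have degree $\leqslant0$. We have $v_{t'}(Z^+)\geqslant v_t(Z)$ for $t'\geqslant t$, and $v_{t'}(Z^-)\geqslant v_t(Z)$ for $t'\leqslant t$.
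\end{lemma}

\begin{proof}
Split $Z=Z_{>0}+Z_{\leqslant0}$ by degree. Then $(1+Z_{>0})^{-1}(1+Z)(1+Z_{\leqslant0})^{-1}=1+Z'$ with $v_t(Z')\geqslant2v_t(Z)$. Repeat with $Z'$ and pass to the limit. The last assertion follows from the signs of the degrees.
\end{proof}

The Frobenius pull-back $\varphi^*\nu$ of a $u$-adic norm $\nu$ with orthogonal basis $\bb$ is the norm for which $\varphi(\bb)$ is orthogonal, with values $p\nu(\bb_j)$. Pull-back multiplies distances by $p$. A monomial basis, with its values $a_{i,j}$ as in section~\ref{secKisin}, defines norms $\nu'_i$ with $\varphi^*\nu'_{i-1}=\nu'_i$.

\begin{lemma}\label{modp}
Let $\nu_i$ be $u$-adic norms on the $\ov M_i$, with values $w_{i,j}$ on orthogonal bases, such that $\dist(\nu_i,\varphi^*\nu_{i-1})\leqslant B$ for all $i$. Then the exponents of $\ov V$ can be ordered so that $\|\theta_{i,j}-w_{i,j}\|\leqslant\frac{2nB}{p-1}$. If $\ov M$ is semisimple, then $\dist(\nu_i,\nu'_i)\leqslant\frac B{p-1}$.
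\end{lemma}

\begin{proof}
Choose orthogonal bases adapted to a Jordan--H\"older filtration. This does not change the multiset of the $w_{i,j}$ modulo $\ZZ$. The Frobenius matrices become block triangular, and by \eqref{distance} their block diagonal parts also satisfy the hypothesis. So we may assume that $\ov M$ is semisimple. If $\delta=\max_i\dist(\nu_i,\nu_i')$, then $p\delta\leqslant B+\delta$. Now apply lemma~\ref{matching}.
\end{proof}

The space $\BB$ is a complete CAT(0) space, and $z\mapsto z(\delta_{\tau,m})$ is concave along geodesics. So $\mathscr F_x$ has a unique minimizer $R(x)$, and
\begin{equation}\label{strong}
\mathscr F_x(z)\geqslant\mathscr F_x(R(x))+(p+1)\rho(z,R(x))^2.
\end{equation}
The balanced norms are the fixed points of $R$.

\begin{lemma}\label{lipschitz}
The map $R$ does not increase $\rho$. Any two of its fixed points have the same balanced slopes.
\end{lemma}

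\begin{proof}
Let $z=R(x)$ and $z'=R(y)$, and put
\[q^\pm=\rho(z',x^\pm)^2+\rho(z,y^\pm)^2-\rho(z,x^\pm)^2-\rho(z',y^\pm)^2.\]
Adding \eqref{strong} for $x$ and for $y$ gives $pq^-+q^+\geqslant2(p+1)\rho(z,z')^2$. In a CAT(0) quadrilateral the sum of the squares of the diagonals is at most the sum of the squares of the sides, and equality forces a flat, possibly degenerate, parallelogram \cite{BN08}. Since $\varphi$ acts isometrically on $\BB$, this gives $q^\pm\leqslant\rho(z,z')^2+\rho(x,y)^2$. Hence $\rho(z,z')\leqslant\rho(x,y)$.

If $z=x$ and $z'=y$ then equality holds, so $x,y,y^+,x^+$ span a flat parallelogram. It lies in an apartment \cite[theorem 11.53]{AB08}, in which $x^+-x=y^+-y$.
\end{proof}

Fix $z\in\BB$, and let $w$ generate $\bigwedge^kW$ for a $k$-dimensional subspace $W\subset D_i$. Write $w=\sum_Iw_I\be_I$ in a $z$-orthogonal basis, and call $I$ \emph{dominant} if $z(w_I\be_I)=z(w)$. For $\tau\mid i$ let $\deg_\tau(w)$ be the sum of the jumps of the filtration that $\Fil_\tau$ induces on the subspace $\gr W$ of the graded space $\gr_zD_i$. If the basis is adapted to $\Fil_\tau$, this is the minimum of $\sum_{j\in I}h_{\tau,j}$ over the dominant $I$.

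\begin{lemma}\label{variation}
Let $z=R(x)$. Let $X_t$ be the path of norms on $D_i$ that runs along geodesics, affinely in $t$, from $x_i^-$ at $t=1/p$ to $z_i$ at $t=1$ and then to $x_i^+$ at $t=p$. Then $t\mapsto X_t(w)$ is concave on $[1/p,1]$ and on $[1,p]$. At $t=1$ its slope drops by at least $\sum_{\tau\mid i}\deg_\tau(w)$, with equality if $k=n$.
\end{lemma}

\begin{proof}
On each interval the function is a minimum of affine functions. In a common orthogonal basis of $z$ and $x^\pm$, let $c^\pm$ be the minimum of $\sum_{j\in I}(x^\pm(\be_j)-z(\be_j))$ over the dominant $I$. The slopes to the left and right of $t=1$ are $-\frac p{p-1}c^-$ and $\frac1{p-1}c^+$.

Take a $z$-orthogonal basis adapted to $W$, and let $z_\epsilon$ be the norm obtained by adding $\epsilon$ to the values of the basis vectors in $W$. For small $\epsilon>0$ this norm depends only on $\gr W$. Consider one of the three objects $x^-,x^+,\Fil_\tau$. By the Bruhat decomposition in $\gr_zD_i$, there is a $z$-orthogonal basis adapted to that object of which a subset spans $\gr W$. Computing each term of $\mathscr F_x(z_\epsilon)$ in its own basis, we find that the derivative at $\epsilon=0$ is
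\[-2\big(pc^-+c^++(p-1)\textstyle\sum_{\tau\mid i}\deg_\tau(w)\big).\]
It is non-negative because $z$ is the minimizer. If $k=n$ then $\epsilon$ can have either sign, so the derivative is zero.
\end{proof}

\section{Computing \texorpdfstring{$\ov M$}{M}}

Fix a $G_K$-stable lattice $T$. Let $\mathscr A$ be the ring of bounded analytic functions on the annulus $(0,p)$, which is a subring of $\OEps[1/p]$. For $t\in[0,p]$ let $H_t$ be the completion of its fraction field at $v_t$. For $t>0$ we have $\gM_i\otimes H_t=D_i\otimes H_t$, and a norm $y$ on $D_i$ extends to a norm $y\otimes v_t$ on this space.

Let $\bb$ be a basis of $\gM_i\otimes\mathscr A$ which is also a basis of $\gM_i\otimes\OEps$, and let $w\in\RR^n$. Let $N_t$ be the norm on $\gM_i\otimes H_t$ for which $\bb$ is orthogonal and $N_t(\bb_j)=w_jt$. We call $N$ a \emph{harmonic family} with \emph{weights} $w$. Two harmonic families agree at $t=0$, so convexity gives
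\begin{equation}\label{max}
\dist(N_t,N'_t)\leqslant\tfrac tp\dist(N_p,N'_p).
\end{equation}

\begin{lemma}\label{dirichlet}
Let $y$ be a norm on $D_i$ with values in $v(E^\times)$. There is a harmonic family $N^y$ with weights in $[-1,0]$ such that $N^y_p=y\otimes v_p$.
\end{lemma}

\begin{proof}
Let $L=p/v(\varpi)\in\ZZ$. Consider the two-dimensional regular local ring
\[\mathscr S=\OO[[\xi,\eta]]/(\xi\eta-\varpi),\]
and put $u=\xi^L$. Then $\mathscr S[1/\varpi]=\bigoplus_{0\leqslant m<L}\xi^m\mathscr A$, which grades $\mathscr S$ by $\ZZ/L$. The valuations $v_0$ and $v_p$ extend to those of the primes $(\eta)$ and $(\xi)$, with value group $v(E^\times)$.

Consider the elements of $\gM_i\otimes\mathscr S[1/\varpi]$ which are integral for $\gM_i$ at $(\eta)$ and integral for $y\otimes v_p$ at $(\xi)$. They form a finitely generated graded $\mathscr S$-module. This module is cut out by conditions at primes of height one, so it is reflexive and therefore free. By Nakayama's lemma it has a homogeneous basis $\xi^{m_j}\bb_j$, with $\bb_j\in\gM_i\otimes\mathscr A$ and $0\leqslant m_j<L$. The basis $\bb$ and the weights $w_j=-m_j/L$ have the required properties.
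\end{proof}

Let $N^0$ be the harmonic family given by a basis of $\gM_i$ and weights $0$. Let $y^0$ be the norm on $D_i$ whose unit ball is $\gM_i/u\gM_i$. We need the rough bound
\begin{equation}\label{rough}
\dist(N^0_t,y^0\otimes v_t)=O(h^2)\qquad\text{for }\tfrac12\leqslant t\leqslant p.
\end{equation}
To see it, let $G_i$ be the Frobenius matrices of $\gM$, and let $S_i$ be the matrix of the inclusion $D_i\subset\MM_i$, with $S_i(0)=1$. Then $S_i=G_i\varphi(S_{i-1})G_i(0)^{-1}$ and $v(G_i(0)^{-1})\geqslant-eh$. By induction the coefficient of $u^m$ in $S_i$ has valuation at least $-eh(1+\log_pm)$. So $v_t(S_i)\geqslant-O(h^2)$. Since $v_t(\det S_i)\leqslant0$, the same holds for $S_i^{-1}$.

\begin{lemma}\label{constant}
Suppose that $\dist(y,y^0)=O(h^2)$, let $N=N^y$, and let $x$ be the restriction of $N_1$ to $D_i$. Then $\dist(N_1,x\otimes v_1)=O(\Delta)$.
\end{lemma}

\begin{proof}
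Let $\bb$ be the basis of $N$, and let $\partial=u\,d/du$ act on $D_i$-valued functions. We first show that
\begin{equation}\label{derivative}
N_1(\partial\bb_j)\geqslant N_1(\bb_j)-O(1).
\end{equation}
Let $\varepsilon$ be a compatible system of primitive $p$-power roots of unity. As $p$ is odd, some $\sigma\in G_K$ fixes $\varepsilon$ and sends $\pi^\flat$ to $\varepsilon\pi^\flat$ \cite[lemma 5.1.2]{Liu08}. The valuation $v_t$ extends to $\Ainf$ by
\[v_t\big(\textstyle\sum[c_m]p^m\big)=\min_m(t\,v^\flat(c_m)+em),\qquad\text{where }v^\flat(\pi^\flat)=1.\]
This extension is multiplicative, $G_K$-invariant, and concave in $t$. We extend it to coefficients in $\OO$ by the tensor product norm, and we extend $N_t$ accordingly. For $t\geqslant1$ we have $e\leqslant v_t([\varepsilon]-1)\leqslant\frac{tep}{p-1}$.

For $r\geqslant1$ consider the concave function
\[t\mapsto N_t((\sigma-1)^r\bb_j)-N_t(\bb_j),\qquad0<t<p.\]
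By lemma~\ref{kisin}(3), $\sigma$ preserves $N^0_t$. Since $\dist(N_t,N^0_t)\to0$ as $t\to0$, the limit of the function at $0$ is at least $0$. On the annulus $(1,p)$ the section $\bb_j$ is a Laurent series with coefficients in $D_i$, and $\sigma-1$ multiplies its $m$th term by $[\varepsilon]^m-1$. Since $\dist(N_t,y\otimes v_t)\to0$ as $t\to p$, the limit at $p$ is at least $r$. So the function is at least $rt/p$ everywhere.

For $1<t\leqslant2$ we have
\[\textstyle\sum_{r\geqslant1}\frac{(-1)^{r-1}}r(\sigma-1)^r\bb_j=\log[\varepsilon]\cdot\partial\bb_j,\]
and $v_t(\log[\varepsilon])=v_t([\varepsilon]-1)\leqslant3e$. Also $r/p-v(r)\geqslant\min_{m\geqslant0}(p^{m-1}-em)\geqslant-O(1)$. Letting $t\to1$ gives \eqref{derivative}.

Write $\bb=\be Y$ for a basis $\be$ of $D_i$, and consider the power series
\[U(z)=Y(u)^{-1}Y(u(1+z))\]
over $H_1$. It is invertible on the open unit disc, because Taylor expansion maps $H_1$ isometrically into the bounded power series. Its coefficients satisfy $\binom\partial r\bb=\bb U_r$. By \eqref{derivative}, lemma~\ref{dwork} applies with $c=O(1)$. Together with the Leibniz rule, it shows that $\binom\partial r$ lowers $N_1$ by at most $O(1+\log_pr)$ on all of $D_i\otimes H_1$.

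The section $g=P_i^h\bb_j$ is a Laurent series $\sum g_mu^m$ on the annulus $(1/p,p)$, with $g_m\in D_i$. By \eqref{max} and \eqref{rough}, $N_t$ is within $O(h^2)$ of $y^0\otimes v_t$ for $t=\frac12,1,2$. Hence $N_1(g_mu^m)\geqslant|m|/2-O(h^2)$. So there is an integer $L=O(h^2)$ such that $N_1(g_mu^m)\geqslant N_1(g)$ for $|m|>L$. The truncation $g'=\sum_{|m|\leqslant L}g_mu^m$ then satisfies $N_1(g')\geqslant N_1(g)$.

Every function $\ZZ\cap[-L,L]\to\ZZ$ is an integral combination of the binomial polynomials of degree at most $2L$. So each term of $g'$ is obtained from $g'$ by an integral combination of the $\binom\partial r$ with $r\leqslant2L$. Therefore $N_1(g_mu^m)\geqslant N_1(g)-O(\Delta)$ for all $m$. This gives $x\otimes v_1\geqslant N_1-O(\Delta)$ on the orthogonal basis $\bb$, and hence everywhere. The inequality $N_1\geqslant x\otimes v_1$ is clear.
\end{proof}

\begin{proposition}\label{model}
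There are harmonic families $N$ on the $\gM_i$, with bases $\bb_i$ and weights $w_i$, and a point $x^\circ\in\BB$, with the following properties.
\begin{enumerate}
\item $\dist(N_t,(x^\circ\circ\varphi^{-r})\otimes v_t)=O(\Delta)$ for $t=p^{-r}$ and all $r\geqslant-1$.
\item Define $G_i$, of type $(w_i,pw_{i-1})$, by $\varphi(\bb_{i-1})=\bb_iG_i$. Then $v_t(G_i^{\pm1})\geqslant-O(\Delta)t$ for $0\leqslant t<1$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a family $y=(y_i)$ of norms with values in $v(E^\times)$, let $y'$ be the family $N_1^y|_D\circ\varphi$, with its values rounded down to $v(E^\times)$. By \eqref{max},
\[\dist(y',z')\leqslant\tfrac1p\dist(y,z)+1.\]
Iterate this map starting from $y^0$. The first step has length $O(h^2)$ by \eqref{rough}. So all the iterates stay within $O(h^2)$ of $y^0$, and one of them satisfies $\dist(y,y')\leqslant2$. Put $N=N^y$ and $x^\circ=N_1|_D$. Then (1) holds for $r=-1$, and it holds for $r=0$ by lemma~\ref{constant}.

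The matrices $G_i^{\pm1}$ lie in $\GL_n(\OEps)$ and are bounded analytic on the annulus $(0,1)$. So $v_t(G_i^{\pm1})$ is concave and vanishes at $t=0$. By the two cases of (1) just proved, its limit at $t=1$ is at least $-O(\Delta)$. This gives (2). Finally, (2) says that $N_t$ is within $O(\Delta)t$ of the pull-back of $N_{pt}$. Summing a geometric series gives (1) for $r\geqslant1$.
\end{proof}

\section{Proof of theorem~\ref{thmA}}

We keep the notation of proposition~\ref{model}. We first deduce the theorem from the following proposition.

\begin{proposition}\label{near}
There is a balanced norm $x$ with $\dist(x,x^\circ)=O(\Delta)$.
\end{proposition}

\begin{proof}[Proof that proposition~\ref{near} implies theorem~\ref{thmA}]
Part (1) follows from the proposition and lemma~\ref{lipschitz}. For part (2), let $\be_i$ be any common orthogonal basis of $x_i$ and $x_i^+$, and write $\bb_i=\be_iY_i$. The path of lemma~\ref{variation} satisfies
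\[X_t(\be_{i,j})=x(\be_{i,j})+(t-1)\tfrac{d_{i,j}}{p-1}\qquad\text{for }1\leqslant t\leqslant p.\]
The matrices $Y_i^{\pm1}$ are analytic on the annulus $(1,p)$. So proposition~\ref{model}(1) and convexity give
\begin{equation}\label{inner}
\dist(N_t,X_t\otimes v_t)=O(\Delta)\qquad\text{for }1\leqslant t\leqslant p.
\end{equation}
Reorder $\bb_i$ by lemma~\ref{matching} at $t=\frac{p+1}2$, and let $cu^m$ be a term of $(Y_i)_{jj}$ of least valuation there. The affine function $v(c)+mt+X_t(\be_{i,j})-w_{i,j}t$ is at least $-O(\Delta)$ on $(1,p)$, and at most $O(\Delta)$ at the midpoint. Its slope is therefore $O(\Delta/p)$, so
\begin{equation}\label{weights}
\big\|w_{i,j}-\tfrac{d_{i,j}}{p-1}\big\|=O(\Delta/p).
\end{equation}
By proposition~\ref{model}(2), every term of the reductions $\ov G_i^{\pm1}$ has degree at least $-O(\Delta)$. So lemma~\ref{modp} applies, with $B=O(\Delta)$, to the norms on $\ov M$ defined by $\bb$ and $w$. Combining it with \eqref{weights} proves (2).
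\end{proof}

\begin{proof}[Proof of proposition~\ref{near}]
For $z\in\BB$, $0\leqslant k\leqslant n$, $r\geqslant0$, and $t=p^{-r}$, let
\[\Psi^r_{i,k}(z)=\sup\big(N_t-(z_i\circ\varphi^{-r})\otimes v_t\big),\]
where the supremum is over the non-zero vectors of $\bigwedge^k(D_{i+r}\otimes H_t)$. By proposition~\ref{model}(2) this has a limit $\Psi_{i,k}(z)$ as $r\to\infty$. Let $\be$ be a common orthogonal basis of $x_i^\circ$ and $z_i$, ordered so that the numbers $c_j=x^\circ(\be_j)-z(\be_j)$ decrease. By proposition~\ref{model}(1),
\begin{equation}\label{partial}
\Psi^r_{i,k}(z)=c_1+\cdots+c_k+O(\Delta).
\end{equation}

We claim that, if $z=R(x)$ and $c_k-c_{k+1}$ exceeds a suitable bound $O(\Delta)$, then
\begin{equation}\label{claim}
(p+1)\Psi_{i,k}(z)\leqslant p\,\Psi_{i-1,k}(x)+\Psi_{i+1,k}(x).
\end{equation}
We also claim that \eqref{claim} always holds with equality for $k=n$.

Let $r\geqslant1$ and $t_0=p^{-r}$. Transport the path of lemma~\ref{variation} by $\varphi^r$ to a path
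\[X'_t=(X_{p^rt}\circ\varphi^{-r})\otimes v_t,\qquad t_0/p\leqslant t\leqslant pt_0.\]
By \eqref{distance}, the supremum $\Psi^r_{i,k}(z)$ is attained at a wedge $\beta$ of $k$ vectors of $\bb_{i+r}$. It suffices to show that $t\mapsto X'_t(\beta)$ is concave. Indeed, $N_t(\beta)-X'_t(\beta)$ is then convex. Its values at the two endpoints are at most $\Psi^{r+1}_{i-1,k}(x)$ and $\Psi^{r-1}_{i+1,k}(x)$, and \eqref{claim} follows in the limit.

Away from $t_0$ the section $\beta$ has no poles, so concavity is clear there. At $t_0$, expand $\beta=\sum_Ig_I\varphi^r(\be_I)$. For every $I$, proposition~\ref{model}(1) gives
\[X'_{t_0}(g_I\varphi^r(\be_I))\geqslant N_{t_0}(\beta)-\textstyle\sum_{j\in I}c_j-O(\Delta).\]
On the other hand $X'_{t_0}(\beta)=N_{t_0}(\beta)-\sum_{j\leqslant k}c_j+O(\Delta)$ by \eqref{partial}. By the assumption on $c_k-c_{k+1}$, only the term with $I=\{1,\ldots,k\}$ has least norm. Write this term as $g\,\varphi^r(w)$, with $w=\be_1\wedge\cdots\wedge\be_k$. For $t$ near $t_0$ we then have
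\[X'_t(\beta)=v_t(g)+X_{p^rt}(w).\]
By lemma~\ref{variation}, the slope of the second summand drops at $t_0$ by at least $p^r\sum_{\tau\mid i}\deg_\tau(w)$. The slope of $v_t(g)$ drops by the number of zeros of $g$ on the circle $t_0$ minus the number of poles.

The poles lie among the roots of $u^{p^r}=\tau(\pi)$ for $\tau\mid i$. For each $\tau$ these $p^r$ roots lie in a single residue disc of the circle, and different $\tau$ give different discs because $p\nmid e$. Fix $\tau$. Take a $z$-orthogonal basis adapted to $\Fil_\tau$, and a dominant $I$ for $w$ with $\sum_{j\in I}h_{\tau,j}=\deg_\tau(w)$. Consider the $I$th coordinate of $\beta$ in the image of this basis under $\varphi^r$. By lemma~\ref{kisin}(2) it has a pole of order at most $\deg_\tau(w)$ at each of the $p^r$ roots. It also equals $w_Ig\cdot(1+g')$ with $v_{t_0}(g')>0$. Such a factor $1+g'$ has as many zeros as poles in each residue disc. So in this disc the poles of $g$ outnumber its zeros by at most $p^r\deg_\tau(w)$. Summing over $\tau$ proves concavity. For $k=n$ all these estimates are equalities and $X'_t(\beta)$ is affine. This proves both claims.

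Let $L$ be a sufficiently large constant multiple of $\Delta$, and let
\[\mathscr K=\{z\in\BB:\ \Psi_{i,n}(z)=0\text{ and }\Psi_{i,k}(z)\leqslant Lk(n-k)\text{ for all }i,k\}.\]
By \eqref{partial}, the set $\mathscr K$ lies within $O(\Delta)$ of $x^\circ$. It contains a point obtained by adding a constant to each $x_i^\circ$. Let $x\in\mathscr K$ and $z=R(x)$. Then $\Psi_{i,n}(z)=0$. Suppose that for some $i$ the function $k\mapsto\Psi_{i,k}(z)-Lk(n-k)$ has a positive maximum, attained at $k$. Then $0<k<n$ and
\[2\Psi_{i,k}(z)-\Psi_{i,k-1}(z)-\Psi_{i,k+1}(z)\geqslant2L.\]
So $c_k-c_{k+1}\geqslant2L-O(\Delta)$ by \eqref{partial}. Now \eqref{claim} gives $\Psi_{i,k}(z)\leqslant Lk(n-k)$, a contradiction. Hence $R$ preserves $\mathscr K$.

Take $z\in\mathscr K$. The function $x\mapsto\limsup_m\rho(x,R^m(z))^2$ is strongly convex, so it has a unique minimizer, and this lies within $O(\Delta)$ of $x^\circ$. By lemma~\ref{lipschitz} the map $R$ does not increase the function. So the minimizer is fixed by $R$.
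\end{proof}

\section{Proof of theorem~\ref{thmB}}\label{secB}

Throughout this section we use the following observation. If $(a_{i,j})$ is $\gamma$-separated, then in type $(a_i,a_i)$ the terms of degree $0$ are the constants on the diagonal, and every other degree has absolute value at least $\gamma$.

\begin{proof}[Proof of part \textup{(1)}]
Let $\gamma=\frac{6B}{p-2}$. By (P1) and lemma~\ref{kisin}(2), $\bb_i=\be_iQ_i^{-1}$ is a basis of $\MM_i$ on the annulus $[\frac12,\frac p2]$. On the circle $\frac12$ we have
\begin{equation}\label{glue}
\varphi(\bb_{i-1})=\bb_i(1+Z_i)A_i,
\end{equation}
where $1+Z_i=A_i\varphi(Q_{i-1})^{-1}A_i^{-1}$. By (P4) and concavity on $[0,1]$ we have $v_{1/2}(A_i^{\pm1})\geqslant-B/2$. By (P2) we have $v_{p/2}(Q_i-1)\geqslant\gamma(\frac p2-1)-B=2B$. Hence $v_{1/2}(Z_i)\geqslant B$.

Suppose that \eqref{glue} holds for some bases with $v_{1/2}(Z_i)\geqslant B$. Let $U_i$ be the part of $Z_i$ of positive degree, and let $c=\min_iv_{1/2}(U_i)$. Replacing $\bb_i$ by $\bb_i(1+U_i)$ replaces $1+Z_i$ by
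\[(1+U_i)^{-1}(1+Z_i)\big(1+A_i\varphi(U_{i-1})A_i^{-1}\big).\]
We have $v_{1/2}(A_i\varphi(U_{i-1})A_i^{-1})\geqslant c+\gamma\frac{p-1}2-B\geqslant c+B$. So the new $Z_i$ differs from $Z_i-U_i$ by a matrix of valuation at least $c+B$. In particular $c$ increases by at least $B$.

Repeating this, we obtain in the limit bases on the annulus $[\frac12,\frac p2]$ for which all terms of $Z_i$ have degree $\leqslant0$. Then $v_t(Z_i)\geqslant B$ for $0\leqslant t\leqslant\frac12$. Thus $A_i'=(1+Z_i)A_i$ is bounded and invertible on the annulus $(0,\frac12]$, lies in $\GL_n(\OEps)$, and reduces to $\ov A_i$.

The formula $\bb_i=\varphi(\bb_{i-1})A_i'^{-1}$ extends these bases successively over the annuli $[\frac1{2p^{r}},\frac1{2p^{r-1}}]$ for $r\geqslant1$. This gives bases of $\MM$ over the Robba ring, with Frobenius matrices $A_i'$. By lemmas~\ref{kedlaya} and~\ref{kisin}(1), the $A_i'$ define the $\varphi$-module of a $G_\infty$-stable lattice in $V$. Its reduction is $V(\ov A)$, which is semisimple. So $\ov V\cong V(\ov A)$.
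\end{proof}

\begin{proof}[Proof of part \textup{(2)}]
Let $\gamma=C\Delta/p$. Choose $T$ with semisimple reduction. Take $\bb,w,G$ from proposition~\ref{model} and $x$ from proposition~\ref{near}. Write $\bb_i=\be_iY_i$ as in the proof of theorem~\ref{thmA}, so that
\[G_i=Y_i^{-1}\Phi_i\varphi(Y_{i-1}).\]

We begin by normalizing these data. Choose a monomial basis of $\ov M$, with values $a_{i,j}$. By lemma~\ref{modp} and \eqref{weights}, we can reorder it, and multiply its vectors and those of $\bb$ by powers of $u$, so that
\[|a_{i,j}-w_{i,j}|=O(\Delta/p)\qquad\text{and}\qquad\big|a_{i,j}-\tfrac{d_{i,j}}{p-1}\big|=O(\Delta/p).\]
Here $w$ is shifted along with $\bb$, so that $N$ is unchanged. From now on all types are taken with respect to $a$. This preserves proposition~\ref{model}(2).

By lemma~\ref{modp}, the terms of the transition matrices between the monomial basis and the reduction of $\bb$, in both directions, have degree at least $-O(\Delta/p)$. As $C$ is large, these degrees are at least $0$. So $\ov G_i$ is the sum of a monomial matrix of degree $0$ and of terms of positive degree. Let $G_i^0$ be a monomial lift to $\OO$ of its part of degree $0$.

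Scale the $\be_{i,j}$ so that $|x(\be_{i,j})-a_{i,j}|\leqslant1$. By \eqref{inner}, $v_t(Y_i^{\pm1})\geqslant-O(\Delta)$ for $1\leqslant t\leqslant p$. So the terms of $Y_i$ of non-zero degree have valuation at least $\gamma(\frac p2-1)-O(\Delta)$ at $t=\frac p2$. As $C$ is large, the part of $Y_i$ of degree $0$ is therefore an invertible diagonal matrix, whose entries have valuation $O(\Delta)$. Scale $\be$ again to make this matrix the identity. Then
\begin{equation}\label{small}
v_{p/2}(Y_i-1)\geqslant\tfrac16C\Delta-O(\Delta).
\end{equation}

We now correct $Y_i^{-1}$ three times using lemma~\ref{birkhoff}, and we omit the index $i$.

First, factor $Y=(1+Z_0^+)(1+Z_0^-)$ on the circle $\frac p2$. The matrix $Q'=(1+Z_0^-)Y^{-1}$ is analytic on the annulus $[\frac12,\frac p2]$. It extends to $t\geqslant\frac p2$ as $(1+Z_0^+)^{-1}$.

Second, on the circle $\frac12$ we have
\[Q'\Phi=(1+Z_0^-)\,G\,\varphi(Y)^{-1}=(1+Z_1)G,\]
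and $v_{1/2}(Z_1)>0$ by \eqref{small} and proposition~\ref{model}(2). Factor $1+Z_1$, and put $Q''=(1+Z_1^+)^{-1}Q'$ for $t\geqslant\frac12$. This matrix extends to $0<t\leqslant\frac12$ by the formula $Q''\Phi=(1+Z_1^-)G$. The right side has reduction $\ov G$.

Third, write $Q''\Phi=(1+Z_2)G^0$ on the annulus $(0,\frac12]$. The coefficients of $Z_2$ are integral, and those of degree $\leqslant0$ are divisible by $\varpi$. Since $v_{1/2}(Z_2)>-\infty$, we have $v_{t_1}(Z_2)>0$ for a small rational $t_1>0$. Factor $1+Z_2$ on the circle $t_1$, and put $Q=(1+Z_2^+)^{-1}Q''$ for $t\geqslant t_1$. This matrix extends to all $t\leqslant t_1$, including negative $t$, by the formula
\begin{equation}\label{outer}
Q\Phi=(1+Z_2^-)G^0.
\end{equation}

Thus $Q$ is analytic on the whole multiplicative group and meromorphic at $0$ and $\infty$. So its entries are Laurent polynomials. It is invertible away from the circle $1$, and near that circle it differs from $Y^{-1}$ by an invertible factor on the left. For $t\geqslant\frac p2$ it equals $(1+Z_2^+)^{-1}(1+Z_1^+)^{-1}(1+Z_0^+)^{-1}$. This gives (P2) and $\det Q(0)=1$, and hence (P1). Conditions (P3) and (P4) follow from \eqref{outer}.

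Finally, $v_1(QY-1)>0$ by construction, and $Y^{-1}\Phi=G\varphi(Y)^{-1}$. So $v_1(Q)$ and $v_1((Q\Phi)^{\pm1})$ are at least $-O(\Delta)$. The size $B$ is therefore $O(\Delta)$, and $\gamma\geqslant\frac{6B}{p-2}$ because $C$ is large.
\end{proof}

\section{Proof of theorem~\ref{thmC}}\label{secC}

\begin{proof}[Proof of part \textup{(1)}]
Let $x$ be balanced, and let $X_t$ be the path of lemma~\ref{variation}. Put
\[\lambda_{i,k}=\tfrac1{p-1}\textstyle\sum_{j\leqslant k}d_{i,j},\qquad \eta_{i,k}=\sum_{\tau\mid i}\sum_{j\leqslant k}h_{\tau,j},\qquad y_k=\sum_{j\leqslant k}s_j-\sum_i\eta_{i,k}.\]
Let $w\in\bigwedge^kD_i$ be decomposable. The slopes of $X_t(w)$ on $[1,p]$ are sums of $k$ of the numbers $d_{i,j}/(p-1)$, so they are at least $\lambda_{i,k}$. For $t\in[1/p,1]$ we have $X_t(w)=X_{pt}(\varphi^{-1}w)$. Some such $w$ has slope $p\lambda_{i-1,k}$ on $[1/p,1]$, and $\sum_{\tau\mid i}\deg_\tau(w)\geqslant\eta_{i,k}$ for every $w$. So lemma~\ref{variation} gives
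\[\xi_{i,k}:=p\lambda_{i-1,k}-\lambda_{i,k}-\eta_{i,k}\geqslant0.\]

Fix $0<k<n$. Let $w_i$ generate the top exterior power of the $i$th part of a $\varphi$-stable subspace with slopes $s_1,\ldots,s_k$. Let $m_i\geqslant m_i'\geqslant\lambda_{i,k}$ be the first and last slopes of $X_t(w_i)$ on $[1,p]$. Then
\begin{equation}\label{total}
s_1+\cdots+s_k=\textstyle\sum_i\big(X_p(w_i)-X_1(w_i)\big)\geqslant(p-1)\sum_im_i'.
\end{equation}
It follows that
\[\textstyle\sum_i\xi_{i,k}+(p-1)\sum_i(m_i'-\lambda_{i,k})\leqslant y_k.\]
Let $\gamma_i=(d_{i,k+1}-d_{i,k})/(p-1)$. Taking second differences of $\xi_{i,k}$ in $k$, and using that the slopes are small, we get
\[p\gamma_{i-1}-\gamma_i\geqslant\textstyle\sum_{\tau\mid i}(h_{\tau,k+1}-h_{\tau,k})-2y_k>(p-1)y_k.\]
Applying this with $\gamma_{i-1}$ minimal shows that $\gamma_i>y_k\geqslant0$ for all $i$.

A slope of $X_t(w_i)$ on $[1,p]$ other than $\lambda_{i,k}$ is at least $\lambda_{i,k}+\gamma_i$. Hence $m_i'=\lambda_{i,k}$. Now lemma~\ref{variation} gives
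\[m_i\leqslant pm'_{i-1}-\eta_{i,k}=\lambda_{i,k}+\xi_{i,k}\leqslant\lambda_{i,k}+y_k,\]
so $m_i=\lambda_{i,k}$ as well. Thus \eqref{total} is an equality. As the corresponding equality for $k=n$ is clear, we get $s_j=\sum_id_{i,j}$ for all $j$, and these numbers are distinct.

Let $w_i'$ correspond to the complementary $\varphi$-stable subspace. The slopes of $X_t(w_i')$ on $[1,p]$ are at most $\lambda_{i,n}-\lambda_{i,k}$. The analogue of \eqref{total} forces equality. So, in a common orthogonal basis of $x$ and $x^+$, the only dominant set for $w_i'$ is $\{k+1,\ldots,n\}$. The set $\{1,\ldots,k\}$ is dominant for $w_i$, because $m_i=\lambda_{i,k}$. Therefore $x(w_i\wedge w_i')=x(w_i)+x(w_i')$, which means that the two subspaces are orthogonal. This holds for every $k$, so the eigenlines are orthogonal.
\end{proof}

\begin{proof}[Proof of part \textup{(2)}]
Order the eigenvectors by slope. By part (1), the basis $\be$ is orthogonal for $x$ and $x^+$ whenever $x$ is balanced. So by theorem~\ref{thmB} there are diagonal matrices $c_i$ and a Pad\'e system $(a_i,Q_i)$ in the bases $\be_ic_i$, with $\ov V\cong V(\ov A)$.

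The matrix $\widetilde Q_i=c_iQ_ic_i^{-1}$ satisfies (P1) and (P2) in the basis $\be_i$. Since the matrix of $\varphi$ is diagonal, (P3) and (P4) show that in type $(a_i,pa_{i-1})$ it is the sum of a monomial matrix of degree $0$ and of terms of negative degree.

These properties determine $\widetilde Q_i$. Indeed, suppose that $Q'$ also has them. By (P1), $Q'\widetilde Q_i^{-1}$ has no poles except at $0$ and $\infty$. Give it the type $(a_i,a_i)$. Its expansion at $0$ is $1$ plus terms of positive degree, and its expansion at $\infty$ has no terms of positive degree. So it equals $1$. The properties are preserved by $\operatorname{Gal}(\ov\QQ_p/F)$, and therefore $\widetilde Q_i$ has coefficients in $F$.

We have
\[c_iA_ic_{i-1}^{-1}=\widetilde Q_i\operatorname{diag}(\alpha_{i-1,1},\ldots,\alpha_{i-1,n}).\]
In column $l$ of this matrix, the coefficient of the term of degree $0$ lies in $\alpha_{i-1,l}F^\times$. The irreducible summands $W$ of $\ov V$ correspond to the cycles of the permutation defined by $\ov A$. Let $J_i(W)$ be the set of $j$ such that $(i,j)$ lies on the cycle of $W$. Multiply the coefficients of degree $0$ along this cycle. The entries of the $c_i$ cancel, so the product is a unit by (P4). It also lies in $F^\times\prod_i\prod_{j\in J_i(W)}\alpha_{i,j}$, which proves the assertion.
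\end{proof}

Let us finally justify the formula for $V_{k,a_p}$ stated after theorem~\ref{thmA}, with $h=k-1$. We have $d_1+d_2=h$ and $d_1\leqslant v(a_p)$. Lemma~\ref{variation} for the line $\Fil^h$ gives $pd_2-d_1\geqslant(p-1)h$, that is, $d_1\leqslant\frac h{p+1}$. Suppose that this inequality is strict, so that $pd_1<d_2$. By the same lemma, no vector has slope $\frac{pd_1}{p-1}$ just before $t=1$ and slope $\frac{d_2}{p-1}$ just after. This means that the path $X_t$ does not turn back in the Bruhat--Tits tree. It therefore lies on the axis of $\varphi$, whose translation length is then $d_2-d_1$. Hence $d_1=v(a_p)$.

\end{document}
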